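# Small-noise stationary measures need not satisfy a large deviation principle, and a smooth counterexample to Mather's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ dissipative vector field on $\mathbb R^d$ whose stationary measures, under small additive Brownian or Lévy noise, satisfy no large deviation principle. In particular, the finite-time principle for locally monotone SPDEs does not pass to the stationary regime. The same vector field gives a negative answer to Mather's problem on the total disconnectedness of the quotient Aubry set of a $C^\infty$ Lagrangian. Conversely, the stationary principle holds whenever this quotient has zero length, and hence for every drift in our class when $d\le3$.

## 1. Introduction

### 1.1 Two questions

Xiong and Zhai [1] proved a finite-time large deviation principle (LDP) for locally monotone SPDEs with Lévy noise. Wu, Zhai and Zhu [2] removed their compactness assumption. A main purpose of such theorems is to describe long-time behaviour. This leads to the first question: *do the stationary measures also satisfy an LDP?*

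The known positive answers restrict the deterministic dynamics.

- Freidlin and Wentzell [3, Ch. 6] assume that the limit sets lie in finitely many equivalence classes of the quasipotential. See [4] for a recent treatment with finitely many equilibria.
- Puhalskii [5] allows jumps and a locally finite set of equilibria.
- For SPDEs there are results for one attracting equilibrium, for example [6, 7], and for finitely many equilibria [8]. For the 2D Navier–Stokes equations with a general attractor, Martirosyan [9] proved exponential tightness and concentration.

To my knowledge, it was not known whether any restriction is needed. Liu, Tran and Yu [10] found non-convergence in a different vanishing-viscosity problem, for Schrödinger ground states with finitely smooth potentials.

The second question comes from weak KAM theory. For a Tonelli Lagrangian with critical value $0$, let $h_t(x,y)$ be the least action from $x$ to $y$ in time $t$, and put
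$$h=\liminf_{t\to\infty}h_t,\qquad \mathcal A=\{x:h(x,x)=0\},\qquad d_{\mathcal A}(x,y)=h(x,y)+h(y,x).$$
The *Mather quotient* is the metric space obtained from the Aubry set $\mathcal A$ by identifying points at $d_{\mathcal A}$-distance $0$. Mather [11] asked: *if the Lagrangian is $C^\infty$, is the quotient totally disconnected?*

There are counterexamples of finite smoothness [11, 12]. The answer is positive in low dimension and for mechanical Lagrangians [13, 14, 15]. Fathi, Figalli and Rifford [15, Thm 1.1] proved that the quotient of a smooth Lagrangian has zero one-dimensional Hausdorff measure in dimension at most $3$. They also proved that its stationary and periodic parts have Hausdorff dimension zero in every dimension. In dimension at most $3$ they answered positively a question of Fathi: is the Aubry set of $\frac12\|v-Y(x)\|^2$ the chain-recurrent set of the vector field $Y$?

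### 1.2 Results

Let $\mathcal V_d$ be the set of smooth $b:\mathbb R^d\to\mathbb R^d$ such that $b(x)+x$ and all its derivatives are bounded. Call a Lévy process $L$ *admissible* if its coordinates are i.i.d. and symmetric, with variance $1$ at time $1$ and jumps bounded by $1$. Put $L^\epsilon_t=\epsilon L_{t/\epsilon}$ and consider
$$dZ_t=b(Z_t)\,dt+dL^\epsilon_t.\tag{1}$$
For Brownian motion $W$, the noise has the law of $\sqrt\epsilon\,W$. For pure jump noise this is the scaling of [1]. Stationary laws exist by the Krylov–Bogolyubov argument, and $\mu_\epsilon$ denotes any choice of them. All LDPs have speed $1/\epsilon$.

**Theorem A.** *There are $d$, $b\in\mathcal V_d$, $Q>1$, $\gamma>0$ and $a<a'$ such that, for every admissible noise,*
$$\liminf_{n\to\infty}\epsilon_n\log\mu_{\epsilon_n}\{x_d\ge a'\}\ge-2\gamma,\qquad \epsilon_n=\tfrac12Q^{-n},$$
$$\limsup_{n\to\infty}\epsilon'_n\log\mu_{\epsilon'_n}\{x_d>a\}\le-3\gamma,\qquad \epsilon'_n=Q^{-n-1/2}.$$
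*Hence $(\mu_\epsilon)$ satisfies no LDP.*

Indeed, a rate function would have infimum at most $2\gamma$ on the closed half-space and at least $3\gamma$ on the larger open one.

**Corollary.** *There is a reaction–diffusion system satisfying all hypotheses of [1] whose stationary measures satisfy no LDP.*

*Proof.* Let each coordinate of $L$ be a difference of independent Poisson processes of rate $1/2$. On $L^2(\mathbb R/\mathbb Z;\mathbb R^d)$ consider $dU=(\nu\,\partial^2U+b(U))\,dt+dL^\epsilon$, with spatially constant noise. The hypotheses of [1] hold because $b$ is Lipschitz and the noise is additive with finitely many jump sizes. Take $4\pi^2\nu>\operatorname{Lip}b$. By Poincaré's inequality, $U$ minus its spatial mean decays exponentially on every path. So the stationary laws are those of (1). ∎

**Theorem B.** *Every closed connected manifold of sufficiently large dimension carries a $C^\infty$ metric and a $C^\infty$ vector field $Y$ such that, for the Lagrangian $\frac12\|v-Y(x)\|^2$:*

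1. *the Mather quotient has a connected component with more than one point;*
2. *some chain-recurrent point of $Y$ is not in the Aubry set.*

The next theorem shows why Theorems A and B belong together. Let $\Lambda(p)=\log\mathbb E\,e^{pL^1_1}$.

**Theorem C.** *Let $b\in\mathcal V_d$ and let $L$ be admissible. Suppose the Mather quotient of $H(x,p)=b(x)\cdot p+\sum_i\Lambda(p_i)$ has zero one-dimensional Hausdorff measure. Then $(\mu_\epsilon)$ satisfies an LDP with a good rate function. This applies whenever the quotient is countable, and to every $b\in\mathcal V_d$ when $d\le3$.*

The dimension in Theorems A and B is very large and has not been optimized. Analytic drifts, and particular equations such as Navier–Stokes, are not decided here.

### 1.3 The idea

Whitney's function [16], which is non-constant on an arc of critical points, needs structure at all scales. Sard's theorem forbids building this structure directly into a smooth gradient field. We let the dynamics generate it instead.

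We store a number on the discs of a Tower of Hanoi, with the $k$-th digit on the $k$-th disc. That disc is never buried more than $k$ deep, and it is refreshed every $2^{k+1}$ steps. So corrupting it takes an error of size at least $16^{-k-1}$, *whatever the base of the number*. In a large base, small errors cannot add up to a change of the leading digit, although they connect any two values by a chain. This gives Theorem B.

For Theorem A, a tower of height $n$ can also count upwards by itself. Each unit of progress requires passing $Q^n$ tests of the noise intensity. The tests are easy to pass when $\epsilon\approx Q^{-n}$. When $\epsilon$ lies between two such scales, they are hard at every height.

Encoding stacks by affine maps and running them in a clocked flow are standard devices [17, 18]. Keeping frequently used data near the top is in the spirit of [19]. The proof of Theorem C uses Puhalskii's flux balance [5]. The zero-length condition is used in a similar way for a different selection problem in [20].

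## 2. Estimates on the noise

We write $|\cdot|$ for the maximum norm, $|\cdot|_2$ for the Euclidean norm, and $\operatorname{osc}(w;I)=\sup_{s,t\in I}|w_t-w_s|$. Admissibility gives $1\le\Lambda''(p)\le\cosh p$, so $\Lambda(p)\le p^2$ for $|p|\le1$.

**(N1)** By the exponential maximal inequality, for $0\le p\le1$,
$$\mathbb P\big(\operatorname{osc}(L^\epsilon;[0,T])\ge a\big)\le2d\,e^{-(pa/2-p^2T)/\epsilon}.$$
In particular, with probability tending to $1$, the oscillation is at most $\epsilon^{2/5}$ on every interval of length $2$ in $[0,\epsilon^{-3}]$.

**(N2)** By Donsker's theorem, $t\mapsto L^\epsilon_{t/\epsilon}$ converges in law to standard Brownian motion.

**(N3)** If $b(x)=-x+g(x)\in\mathcal V_d$, then
$$\mu_\epsilon\{|x|>\sup|g|+a\}\le2d\,e^{-(a-1)/\epsilon}.$$
To see this, use variation of constants and let $t\to\infty$. Each coordinate $O$ of $\int_0^te^{s-t}dL^\epsilon_s$ satisfies $\mathbb Ee^{\pm O/\epsilon}\le e^{1/(2\epsilon)}$.

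**(N4)** If $\phi(0)=0$ and $|\dot\phi|\le V$, then for small $\epsilon$,
$$\mathbb P\Big(\sup_{[0,1]}|L^\epsilon-\phi|\le\epsilon^{2/5}\Big)\ge\tfrac12e^{-(dV^2+1)/\epsilon}.$$
Indeed, choose $p(t)$ with $\Lambda'(p_i)=\dot\phi_i$, so that $|p|\le V$. Tilt the law by the density $\exp\big(\epsilon^{-1}\int p\cdot dL^\epsilon-\epsilon^{-1}\int\sum_i\Lambda(p_i)\,dt\big)$. Then $L^\epsilon-\phi$ and $\int p\cdot d(L^\epsilon-\phi)$ are martingales of variance $O(\epsilon)$. With tilted probability at least $1/2$, both stay within $\epsilon^{2/5}$ of zero. On that event the density is at most $e^{(dV^2+1)/\epsilon}$.

**First constants.** Put $c_1=10^{-6}$. On $\mathbb R^R$ let $\|y\|=|y|_2/\sqrt R$, so $\|y\|\le|y|$. For Brownian motion in $\mathbb R^R$, the martingale $\|W_t\|^2-t$ has variance $2/R$ at time $1$. Fix $R$ so large that
$$\mathbb P\Big(\sup_{t\le1}\|W_t\|<2,\ \|W_1\|>3/4\Big)>e^{-c_1/10}.\tag2$$
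Then fix an integer $A$ such that $Q=2A$ satisfies
$$Q\ge16^8,\qquad c_1Q^{1/2}\ge\log(2R).\tag3$$
Put $B=AQ$ and $T_k=2Q^k=2^{k+1}A^k$.

## 3. The machine

### 3.1 Definition

There are three pegs, indexed by $\mathbb Z/3$. Each holds a stack of labelled discs. An *ordinary* label consists of:

- a phase, *on* or *off*;
- a message in $\{-1,0,1\}$;
- a fast digit in $\{0,\dots,A-1\}$ and a fast carry in $\{0,1\}$;
- a slow digit in $\{-1,\dots,B\}$ and a slow carry in $\{-1,0,1\}$.

There are also two *base* labels, both with message $0$. The *idle* label has both carries $0$. The *active* label has both carries $1$.

**Updating a label.** Suppose a disc moves in direction $\iota=\pm1$ onto a disc labelled $\ell'$. A base label is unchanged. An ordinary label changes as follows.

1. Its phase flips.
2. If it becomes on, it copies the message of $\ell'$, and its incoming carries are the carries of $\ell'$. If it becomes off, its message becomes $-\iota$, and its incoming carries are $0$.
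3. Each digit and carry are updated by
$$\text{old digit}+\text{incoming carry}=\text{new digit}+\text{radix}\times\text{new carry},$$
with $0\le\text{new digit}<\text{radix}$. The radix is $A$ for the fast digit and $B$ for the slow one.

**One step.** The control state is $(i,\sigma)\in\mathbb Z/3\times\{\star,-1,0,1\}$. The *instruction* is $\iota=1$ if $\sigma=\star$, and $\iota=\sigma$ otherwise.

- If $\iota\ne0$, pop the top disc of peg $i+\iota$ and push it, updated, on peg $i-\iota$.
- If $\iota=0$, push an idle disc on each of the pegs $i\pm1$.

Peg $i$ is not touched. If $\sigma=\star$, the new control state is $(i-1,\text{message just written})$. Otherwise it is $(i-1,\star)$.

A step is a *tick* if $\sigma=\star$ and the fast carry just written is $1$. Its *output* is the slow carry just written if $\sigma=\star$, and $0$ otherwise.

**Real encoding.** A state $x$ consists of four registers, one for the control and one for each peg. A register is a real vector with one coordinate for each symbol of its alphabet. Write $[\ell]$ for the basis vector of the symbol $\ell$.

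A register $v$ *reads* $\ell$ if $|v-[\ell]|\le1/3$. A state is *legal* if all four registers read a symbol. The legal states form disjoint closed boxes, indexed by the finite set $\Omega$ of possible readings.

Define $F$ on legal states by performing the step prescribed by the reading, with
$$\text{push }\ell:\ v\mapsto[\ell]+v/8,\qquad\text{pop, having read }\ell:\ v\mapsto8(v-[\ell]).$$
The new control state is pushed on the control register. On each box, $F$ is the time-one map of an affine vector field.

A *run* is any sequence $(x_t)$ of legal states indexed by an integer interval. Its *errors* are $\xi_t=x_{t+1}-F(x_t)$. We write $i_t$, $\iota_t$ and $\ell_t$ for the untouched peg, the instruction and the label written at step $t$. A subinterval $J$ is *$k$-clean* if $|\xi_t|\le16^{-k-1}$ whenever $t,t+1\in J$.

**Lemma 1.** *In a $k$-clean interval, let step $s$ push $\ell$ on a register, and let $0<t-s\le2^{k+1}$. Suppose the steps strictly between $s$ and $t$ never pop this entry, never have more than $k$ entries above it, and leave it on top. Then the register reads $\ell$ at step $t$.*

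*Proof.* Use induction on $t-s$. Each intermediate pop reads the symbol of its matching push, so the two affine maps cancel. Each error is multiplied by at most $8^k$. Before step $s$ the register has norm at most $4/3$. At step $t$ its distance from $[\ell]$ is therefore at most $\frac16+2^{k+1}8^k16^{-k-1}<\frac13$. ∎

### 3.2 Every clean run organizes itself into a tower

Given an integer origin $o$, put $D_j=o+2^j+2^{j+1}\mathbb Z$. A *$k$-block* is a $k$-clean interval $J$ with an origin such that:

- **(B1)** For $j\le k$ and $t\in D_j\cap J$, we have $\iota_t=(-1)^j$. If also $t+2^j\in J$, then $\iota_{t+2^j}$ is the message of $\ell_t$.
- **(B2)** For $j<k$ and $t\in D_j\cap J$, the label $\ell_t$ is ordinary. It is on exactly when $t-2^j\in D_{j+1}$.

Apply Lemma 1 to the control register. It shows that every $0$-clean interval is a $0$-block, with $D_0$ the $\star$-steps, and that $i_{t+1}=i_t-1$ there.

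**Lemma 2.** *Let $J$ be a $k$-block. In (a) and (b), let $j\le k$ and $t\in D_j\cap J$.*

*(a) If $t-2^{j+1}\in J$, the label popped at step $t$ is $\ell_{t-2^{j+1}}$.*

*(b) If $s=t-2^j\in J$ and $\iota_s=(-1)^{j+1}$, the destination peg of step $t$ reads $\ell_s$.*

*(c) Either the labels $\ell_t$, $t\in D_k\cap J$, are all ordinary, or they all equal one base label. In the first case, let $J'$ be $J$ without its first $2^k$ steps. There is an origin, giving the same $D_0,\dots,D_k$, for which (B2) holds on $J$ also for $j=k$ and every $(k+1)$-clean subinterval of $J'$ is a $(k+1)$-block.*

*Proof.* Put $\iota=(-1)^j$, which is congruent to $2^j$ modulo $3$. Thus $i_{s+2^j}=i_s-\iota$.

We first show the following. If $j\le k$, $s\in o+2^j\mathbb Z$ and $s,s+2^j\in J$, the steps strictly between them transfer the top $j$ discs of peg $i_s$ to peg $i_{s+2^j}$ and move no other disc.

This is trivial for $j=0$. To pass from $j$ to $j+1$, let $s\in o+2^{j+1}\mathbb Z$. First, $j$ discs go from $i_s$ to $i_s-\iota$. Then step $s+2^j\in D_j$ moves one disc from $i_s$ to $i_s-2\iota$. Finally, the $j$ discs go from $i_s-\iota$ to $i_s-2\iota$. This proves the assertion.

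(a) Step $t-2^{j+1}$ pushes on the peg $p=i_{t-2^j}$. Then $j$ discs are transferred onto $p$, step $t-2^j$ leaves $p$ untouched, and the $j$ discs are transferred away. Step $t$ pops peg $i_t+\iota=p$. Apply Lemma 1.

(b) Steps $s$ and $t$ both have destination $i_s+\iota=i_t-\iota$. This is the auxiliary peg of the transfer between them. Apply Lemma 1.

(c) The alternative follows from (a). In the ordinary case the phases alternate along $D_k\cap J$. Change $o$ by a multiple of $2^{k+1}$ so that $t+2^k\in D_{k+1}$ when $\ell_t$ is off. This gives (B2) for $j=k$.

Let $s\in D_{k+1}\cap J'$. Then $\ell_{s-2^k}$ is off, so its message is $(-1)^{k+1}$. By (B1), $\iota_s=(-1)^{k+1}$. If $s+2^{k+1}\in J$, then (b) shows that step $s+2^k$ copies the message of $\ell_s$. By (B1), this message is $\iota_{s+2^{k+1}}$. So (B1) holds on $J'$ for $j=k+1$. ∎

### 3.3 The counting inequality

A *$k$-test* is a pair of consecutive ticks exactly $T_k$ steps apart. The next estimate is the heart of the construction. It makes no assumption on the initial contents of the pegs.

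**Proposition 3.** *For every finite run, with $G_k$ the number of its $k$-tests,*
$$\text{total output}\le8+8\cdot16^8\sum_t|\xi_t|^8+\sum_{k\ge0}Q^{-k}G_k.\tag4$$

*Proof.* Let $E_k$ be the number of errors larger than $16^{-k-1}$. We build a family of blocks in generations.

Generation $0$ consists of the maximal $0$-clean intervals. Let $J$ be a $k$-block of generation $k$. If the base case of Lemma 2(c) holds, $J$ has no children. Otherwise its children are the maximal $(k+1)$-clean subintervals of $J'$. The process ends, because children are shorter than their parent. Generation $k$ has at most $E_k+1$ blocks.

Let $N_k(J)$ be the sum of the slow carries of $\ell_t$ over $t\in D_k\cap J$. The total output is the sum of $N_0$ over generation $0$.

*Ordinary blocks.* Sum the slow update rule over all $t\in D_k\cap J$ except the first. By Lemma 2(a) the digits telescope, and contribute at most $B-1$. By Lemma 2(b),(c) the incoming carries are those written on $D_{k+1}\cap J'$, except possibly the last. Hence
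$$N_k(J)\le2+B^{-1}\sum_{J''\text{ child of }J}N_{k+1}(J'').\tag5$$

*Idle blocks* have $N_k(J)=0$.

*Active blocks.* The fast carry is $1$ at every step of $D_k\cap J$. Let $j<k$. Suppose that, on a final segment of $J$, the steps of $D_{j+1}$ with fast carry $1$ are those of one residue class modulo $P$. Discard $2^j$ more steps. By (B2) and Lemma 2(a),(b), the fast digit at level $j$ is incremented once every $P$ steps, and overflows at every $A$-th increment. So the same statement holds for $D_j$ with modulus $AP$.

Descending to $j=0$, we find that after the first $2^k$ steps of $J$ the ticks occur exactly every $T_k$ steps. The number $G(J)$ of $k$-tests in $J$ is therefore at least $|J|/T_k-3$. Hence
$$N_k(J)\le2^{-k-1}|J|+1\le A^k(G(J)+4).\tag6$$

Iterate (5) and use (6) and $A/B=1/Q$. The total output is at most $\sum_kQ^{-k}(4E_k+4+G_k)$. Finally, $Q\ge16^8$ gives $\sum_kQ^{-k}\mathbf 1\{|\xi|>16^{-k-1}\}\le2(16|\xi|)^8$. ∎

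### 3.4 Finite towers

A state is *exact* if each register equals $\sum_{m\ge0}8^{-m}[s_m]$ for some sequence of symbols $s_m$. Exact states form a compact set that $F$ maps into itself. Each of their registers is within $1/7$ of a basis vector.

For $n\ge1$, an *$n$-tower* is an exact state with control reading $(0,0)$ and the following pegs. From the top, peg $0$ holds $n$ ordinary discs in phase on, numbered $0,\dots,n-1$, and then a base disc numbered $n$. All other discs are idle. The *value* of the tower is $\sum_{k<n}a_kB^{n-1-k}$, where $a_k$ is the slow digit of disc $k$. Put $P_n=3\cdot2^{n+1}$.

**Lemma 4.** *Let $(\bar x_t)_{t\ge0}$ be the $F$-orbit of an $n$-tower.*

*(a) The orbit is an $n$-block with origin $0$. Disc $k$ moves at the times $D_k$, and $\iota_t=0$ on $2^{n+1}\mathbb Z$. At multiples of $P_n$ the state is again an $n$-tower.*

*(b) Suppose the base is active and all digits are $0$. Then the ticks are the steps $mT_n-1$, $m\ge1$. The output is $1$ at the steps $mQ^nT_n-1$ and $0$ at all other steps.*

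*(c) Suppose the base is idle, the fast digits are $0$ and the value is $v$. Then there are no ticks, and the total output is $\lfloor v/B^n\rfloor$. Eventually the pegs are $P_n$-periodic and depend only on $v\bmod B^n$.*

*(d) There are absolute constants $c,C>0$ with the following property. Let $16^n\rho\le c$, $|x_0-\bar x_0|\le\rho$, and $x_{t+1}=F(x_t)+\xi_t$ with $|\xi_t|\le\rho$. Then $x_t$ has the same reading as $\bar x_t$, and $|x_t-\bar x_t|\le C16^n\rho$, for all $t$.*

*Proof.* (a) Suppose the orbit is a $k$-block with origin $0$, as it is for $k=0$. The steps before $2^k$ transfer the top $k$ discs, so step $2^k$ moves disc $k$. If $k<n$, this disc becomes off. So Lemma 2(c) keeps the origin $0$. No steps need to be discarded, because $[0,2^k)$ meets neither $D_k$ nor $D_{k+1}$. At level $n$, the base sends message $0$. The transfer property and (B2) give the last assertion.

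(b), (c) For $k\ge1$, each carry written by disc $k$ is read exactly once, by disc $k-1$, after $2^{k-1}$ steps. The initial messages and carries are never used. So the digits perform ordinary addition with carries.

In (b), the $m$-th unit from the base produces a carry out of disc $0$, if it gets that far, at step $m2^{n+1}-1$. This happens for the fast digits when $A^n\mid m$, and for the slow digits when $B^n\mid m$. In (c), nothing comes from the base. The carries die out level by level, leaving the expansion of $v\bmod B^n$.

(d) While the readings agree, the difference $x_t-\bar x_t$ evolves linearly. A push divides it by $8$ and a pop multiplies it by $8$. Only $n+1$ discs ever move, and each peg receives a new idle disc in every $2^{n+2}$ consecutive steps. So an error is multiplied by at most $8^{n+1-\lfloor m/2^{n+2}\rfloor}$ over $m$ steps. These factors sum to at most $C16^n$. The control register only contracts. For small $c$ the difference stays below $\frac13-\frac17$, so the readings continue to agree. ∎

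## 4. The vector field

The state is $(X,y,u)$, where $X=(z,r,x)$. Here $z\in\mathbb C$ is a clock, $r\in\mathbb R^\Omega$ holds the current reading, and $x$ is the machine. The variable $y\in\mathbb R^R$ tests the noise, and $u\in\mathbb R$ records the output.

### 4.1 The equations

**Clock.** Write $z=|z|e^{2\pi i\theta}$. On the annulus $\frac12\le|z|\le\frac32$, let $\dot\theta=1$ and $\frac{d}{dt}|z|=1-|z|$. Extend this smoothly to $\mathbb C$, with $\dot z=-z$ for large $|z|$.

Choose smooth, compactly supported functions $g_1,\dots,g_4\ge0$ of $z$. On the annulus they depend only on $\theta$, and are supported in the phase intervals
$$[0.1,0.2],\qquad[0.3,0.5],\qquad[0.7,0.8],\qquad[0.8,0.9]$$
respectively. We require $g_2=1$ on $[0.35,0.45]$, and $\int g_m\,d\theta=1$ for $m=1,3,4$.

**Machine.** For $\omega\in\Omega$, let $\chi_\omega$ be smooth with values in $[0,1]$, equal to $1$ on box $\omega$ and $0$ on the other boxes. Let $V_\omega$ be an affine field whose time-one map is $F$ on box $\omega$, moving each register along a straight segment. Let $\psi:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $1/3$ and $1$ above $2/3$. For $|r|,|x|\le10$ set
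$$\dot r_\omega=10g_1(z)(\chi_\omega(x)-r_\omega),\qquad\dot x=g_3(z)\sum_\omega\psi(r_\omega)V_\omega(x).$$
Interpolate to $-(r,x)$ for large $(r,x)$, using a cutoff in $(r,x)$. Call the resulting field $b_0(X)$. Put
$$\operatorname{Tick}(r)=\sum_{\omega\text{ a tick}}\psi(r_\omega),\qquad\operatorname{Out}(r)=\sum_\omega\psi(r_\omega)\,\text{output}(\omega).$$

Call $X$ *ready* if $\big||z|-1\big|\le\frac14$, $|\theta|\le0.01$, $|r|\le2$ and $x$ is legal. From a ready state, the flow first brings $r$ within $3e^{-10}$ of the basis vector of the reading. It then applies exactly $F$ to $x$.

Let $\mathcal G$ be the union of the unit-time orbits starting from $z=1$, $r\in[0,1]^\Omega$ and $x$ exact. This set is compact and forward invariant. Choose a compact neighbourhood $\mathcal G'$ of $\mathcal G$ on which $\big||z|-1\big|\le\frac14$, and in which every point with $|\theta|\le0.01$ is ready.

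**Alarm function.** Choose smooth functions with values in $[0,1]$ as follows.

- $\alpha_0(X)$ is $0$ near $\mathcal G$, and $1$ outside a compact subset of the interior of $\mathcal G'$.
- $\alpha_1(y)$ is $0$ for $\|y\|\le3$, and $1$ for $\|y\|\ge4$.
- $\alpha_2(y)$ is $1$ for $\|y\|\le\frac14$, and $0$ for $\|y\|\ge\frac13$.
- $\zeta(y)$ has compact support, and is $1$ for $\|y\|\le10$.

Put
$$\alpha=\alpha_0(X)+\alpha_1(y)+g_2\operatorname{Tick}(r)\,\alpha_2(y),\qquad\lambda=10g_3\operatorname{Tick}(r)\,\zeta(y)+1-\zeta(y).$$
Thus each tick checks that $y$ is not too small, and then resets it.

**The full system.** For a càdlàg driving path $w=(w^X,w^y,w^u)$, consider
$$\begin{aligned}dX&=b_0(X)\,dt+dw^X,\\ dy&=-\lambda y\,dt+dw^y,\\ du&=\big[g_3\operatorname{Out}(r)-g_4\sin2\pi u-K\alpha\tanh u-f(u)\big]dt+dw^u.\end{aligned}\tag7$$
The four terms in the last drift add the output, round towards an integer, reset towards $0$, and confine.

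Let $C_1$ bound $|g_3\operatorname{Out}|+g_4$, and let $M$ be a large integer, chosen later. Take $f$ smooth and nondecreasing, with $f(u)=u$ for large $|u|$ and
$$f=0\text{ on }[0,4M],\qquad f(-1)\le-C_1-1,\qquad f(4M+1)\ge C_1+1.$$
The drift of (7) belongs to $\mathcal V_d$. Both $X$ and $(X,y)$ solve closed equations that do not involve $M$, $K$ or $f$.

### 4.2 Pathwise properties

In this subsection, the constants $C$, $C_2$, $\delta$ and $\kappa$ do not depend on $M$, $K$ or $f$.

Take $\theta\in[-\frac12,\frac12)$, with $\theta=0$ at $z=0$. Put $\tau_0=0$ and $\tau_{j+1}=\tau_j+1-\theta(\tau_j)$. *Step $j$* is the time interval $[\tau_j,\tau_{j+1}]$, whose length lies in $(\frac12,\frac32]$. Let $\eta_j$ be the oscillation of $w^X$ on it.

For small constants $\delta,\kappa\le0.01$ we use the following terms.

- Step $j$ is *quiet* if $\eta_j\le\delta$. It is *regular* if, in addition, $X(\tau_j)$ is ready.
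- The path $w^u$ is *calm* if it oscillates by at most $\delta$ on every interval of length at most $2$.
- An *alarm* is a time interval of length $\kappa$ on which $\alpha\ge1$.

Consecutive regular steps define a run $x_j=x(\tau_j)$ of the machine.

**Lemma 5.** *For sufficiently small $\delta$ and $\kappa$:*

*(a) In a regular step $j$, we have $|x_{j+1}-F(x_j)|\le C\eta_j$. The phase at time $\tau_j+s$ is within $0.02$ of $s$ modulo $1$, and $\int g_3\,dt\ge0.9$. Whenever $g_2$ or $g_3$ is nonzero, $\operatorname{Tick}$ and $\operatorname{Out}$ have exactly the values prescribed by the reading of $x_j$.*

*(b) If steps $j-1$ and $j$ are quiet and contain no alarm, then step $j$ is regular.*

*(c) Let a step be regular and $w^u$ calm. If $u\ge0$ during the step, $\lceil u-\frac14\rceil$ increases by at most the output. If $u\le4M$ and $\alpha=0$ during the step, $\lfloor u+\frac14\rfloor$ increases by at least the output.*

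*Proof.* (a) By Gronwall's inequality, $X$ stays within $C\eta_j$ of the unperturbed orbit of $X(\tau_j)$. Use this and the plateaus of $\psi$.

(b) The field $b_0$ is bounded on $\mathcal G'$, and $\{\alpha_0<1\}$ is at positive distance from the complement of $\mathcal G'$. So a quiet step starting outside $\mathcal G'$ begins with an alarm. Hence $X(\tau_{j-1})$ and $X(\tau_j)$ lie in $\mathcal G'$. The clock then stays in the annulus during step $j-1$, and $|\theta(\tau_j)|\le C\delta\le0.01$. So $X(\tau_j)$ is ready.

(c) Drop the terms containing $K$ and $f$. Without noise, the step adds the output to $u$ and then applies the time-one map of $\dot u=-\sin2\pi u$. This map is increasing and sends $[m-\frac14,m+\frac14]$ into $[m-\frac18,m+\frac18]$ for each integer $m$. The noise changes the result by at most $C\delta\le\frac18$. The dropped terms are nonpositive in the first case and nonnegative in the second. Conclude by scalar comparison. ∎

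Fix $\delta$ and $\kappa$, and choose $K$ with $K\kappa\tanh\frac14\ge4M+3+C_1$. For calm $w^u$, the signs of the terms in (7) give three facts.

- **(U1)** $u_t\in[-2,4M+2]$ for $t\ge2|u_0|$. If $u_0\ge-2$, then $u_t\ge-3$ for all $t$.
- **(U2)** If $u\le4M+2$ at the start of an alarm, then $u\le\frac14$ at some time during it.
- **(U3)** The positive part of $u$ increases by at most $C$ over any time interval of length at most $2$.

For ticks $j<j'$ in a run of regular steps, put $I_{j,j'}=[\tau_j+0.6,\tau_{j'}+0.6]$. The intervals of distinct tests have disjoint interiors. A $k$-test has $Q^k\le|I_{j,j'}|\le3Q^k$.

**Lemma 6.** *(a) If $\operatorname{osc}(w^y;I_{j,j'})\le0.01$, then $I_{j,j'}$ contains an alarm.*

*(b) Let $[s-1,t]$ be covered by regular steps that are not ticks. Suppose $w^y$ oscillates by at most $1$ on its unit subintervals, and $\|w^y_t-w^y_s\|>10$. Then $[s-1,t]$ contains an alarm.*

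*Proof.* Since $\lambda\ge0$, variation of constants and integration by parts give
$$\|y_t\|\le e^{-\int_s^t\lambda}\|y_s\|+\operatorname{osc}(w^y;[s,t]).\tag8$$
In the absence of alarms, every interval of length $\kappa$ contains a time with $\|y\|<4$.

(a) Suppose there is no alarm, and take such a time at the beginning of $I_{j,j'}$. By (8), $\|y\|\le5$ from then on. After the reset in step $j$, we have $\|y\|\le4e^{-9}+0.01<\frac14$. So $\alpha\ge1$ on $[\tau_{j'}+0.37,\tau_{j'}+0.43]$, a contradiction.

(b) If there is no alarm, (8) gives $\|y\|\le5$ on $[s,t]$. Then $\lambda=0$ there, and $\|w^y_t-w^y_s\|=\|y_t-y_s\|\le10$. ∎

For an interval $J$ of steps, let $\Gamma(J)$ be the sum of $Q^{-k}$ over all $k\ge0$ and all $k$-tests in runs of regular steps of $J$.

**Proposition 7.** *There is $C_2$ such that the following holds for $M\ge C_2$. Suppose $w^u$ is calm, $s<t$, $u_s\le1$ and $u_t>2M$. Then $[s,t]$ contains an interval $J$ of steps with no alarm and with*
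$$M\le C_2\sum_{j\in J}\min(\eta_j,1)^8+\Gamma(J).\tag9$$

*Proof.* Pass to an open subinterval on which $1<u\le2M$ and $u$ crosses from level $1$ to level $2M$. By (U2), it contains no alarm. Let $J$ consist of the whole steps inside it. By (U3), $\lceil u-\frac14\rceil$ gains at least $2M-C$ over $J$.

Write $\Sigma$ for the sum in (9). By Lemma 5(b), at most $1+2\delta^{-8}\Sigma$ steps of $J$ are irregular. Each contributes at most $C$ to the gain. On each maximal run of regular steps, apply Lemma 5(a),(c) and Proposition 3. Summing gives $2M-C\le C+C\Sigma+\Gamma(J)$. ∎

## 5. Proof of Theorem A

Drive (7) by
$$w=(s_1L^{\epsilon,X},\,L^{\epsilon,y},\,s_2L^{\epsilon,u}),$$
where the superscripts denote groups of coordinates and $s_1,s_2\in(0,1]$. Then $(X/s_1,y,u/s_2)$ solves an equation of the form (1).

Put $\vartheta=4c_1C_2$ and $s_1=1/(4\vartheta+4)$. This fixes the equation for $(X,y)$, and with it the constant $C_0$ in §5.1. Next take $M$ large, with $M\ge\max(C_2,12C_0/c_1)$, and choose $f$ and $K$ as above. Finally, using (N1), take $s_2$ so small that $w^u$ fails to be calm on $[0,\epsilon^{-3}]$ with probability at most $e^{-c_1M/\epsilon}$ for small $\epsilon$. None of these choices depends on the admissible noise.

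We prove the theorem with $\gamma=c_1M/6$, for the sets $\{u\ge3M\}$ and $\{u>2M\}$. The process starts from its stationary law.

### 5.1 The lower bound

Let $\epsilon=\frac12Q^{-n}=1/T_n$.

*Starting a tower.* By (N3), (U1) and stationarity, $u_0\ge-2$ with probability tending to $1$. By (N3) for the equation of $(X,y)$, this pair lies with probability tending to $1$ in a ball that does not depend on $M$.

Consider the target point with $z=1$, $r=0$, $y=0$ and $x$ an active $n$-tower with zero digits. The straight path to it from any point of the ball, in unit time, is produced by a driving path of bounded speed. By (N4) and Gronwall's inequality, $(X_1,y_1)$ is within $C\epsilon^{2/5}$ of the target with conditional probability at least $e^{-C_0/\epsilon}$. The constant $C_0$ does not depend on $n$ or $M$. Count time and steps from this moment.

*Running the tower.* By (N1), with probability tending to $1$, $w^u$ is calm throughout and $\eta_j\le\epsilon^{2/5}$ for all steps up to time $\epsilon^{-3}$. By (3), $16^n\le\epsilon^{-1/8}$, so $16^n\epsilon^{2/5}\to0$.

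Apply Lemmas 4(d) and 5(a) inductively. The machine stays within $o(1)$ of the exact tower orbit, and $\theta(\tau_j)=O(\epsilon^{2/5})$. The distances from $|z|$ to $1$ and from $r$ to $[0,1]^\Omega$ contract in each step, up to errors $O(\epsilon^{2/5})$. Hence all steps are regular, with length $1+o(1)$, and $\alpha_0=0$ throughout. The ticks and outputs are those of Lemma 4(b).

*Passing the tests.* Cut time at the points $\tau_j+0.6$, where $j$ is a tick. Each resulting interval $[s,s']$ has length $(1+o(1))/\epsilon$. On it, require that $w^y$ oscillate by at most $0.01$ on unit subintervals and that
$$\sup_{s\le t\le s'}\|w^y_t-w^y_s\|\le2,\qquad\|w^y_{s'}-w^y_s\|\ge\tfrac34.$$
Conditionally on the path of $X$, these events are independent. By (N1), (N2) and (2), each has probability at least $e^{-c_1/10}$ for large $n$.

These events force $\alpha=0$. Indeed, suppose $\|y_s\|\le2.5$ and $s$ lies in a tick. By (8), $\|y\|\le2.51$ on $[s,s+0.3]$, and $\|y_{s+0.3}\|\le0.02$. On the rest of the interval $\lambda=0$, so
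$$\|y_t-(w^y_t-w^y_s)\|\le0.03.$$
This bound also holds on the first interval, where $y$ starts at $o(1)$. It gives $\|y\|\le2.03$, and $\|y\|\ge0.7$ during the last unit of time. That last unit is the only place where $g_2\operatorname{Tick}$ can be nonzero. So $\alpha=0$ on $[s,s']$, and the argument repeats on the next interval.

Impose these events on the first $(4M+4)Q^n+1$ intervals. They last $O(\epsilon^{-2})$ in total and contain $4M+4$ outputs equal to $1$. Since $Q^n=1/(2\epsilon)$, their joint probability is at least $e^{-c_1M/(4\epsilon)}$ for large $M$.

By (U1) and Lemma 5(c), $u$ then exceeds $4M$ at some time. By (U3), $u\ge3M$ at the preceding integer time. Stationarity and a union bound give
$$\epsilon^{-3}\mu_\epsilon\{u\ge3M\}\ge\tfrac12e^{-(C_0+c_1M/4)/\epsilon}\ge\tfrac12e^{-2\gamma/\epsilon}.$$

### 5.2 The upper bound

Let $\epsilon=Q^{-n-1/2}$ and $T=\epsilon^{-3}$. By (N3), choose $C_M$ with $\mathbb P(|u_0|>C_M)\le e^{-c_1M/\epsilon}$. By (U1), (U2) and Proposition 7, the event $\{u_T>2M\}$ is contained in the union of four events:

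1. $|u_0|>C_M$, or $w^u$ is not calm on $[0,T]$;
2. there is no alarm in $[T/2,T]$;
3. $\sum_{j\le2T}\min(\eta_j,1)^8\ge M/(2C_2)$;
4. some interval $J$ of steps, with indices at most $2T$, has no alarm and has $\Gamma(J)\ge M/2$.

Event 1 has probability at most $2e^{-c_1M/\epsilon}$.

The path $w^y$ is independent of the initial state and of $X$. The steps, ticks and tests are determined by $X$. By (N1), (N2) and (2), for small $\epsilon$:

$(\ast)$ *If $t-s=400/\epsilon$, the conditions on $w^y$ in Lemma 6(b) hold with probability at least $1/2$.*

*Event 2.* Start from any state and consider a time window of length $2000/\epsilon$. With probability tending to $1$, all its steps are quiet. Condition on such a path of $X$.

If a step other than the first is irregular, there is an alarm by Lemma 5(b). Otherwise these steps form a run. If the run has at most one tick, then $(\ast)$ gives an alarm with probability at least $1/2$. If it has two ticks, Lemma 6(a) gives an alarm whenever $w^y$ oscillates by at most $0.01$ on the whole window. By (N2), that has probability bounded away from $0$.

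So each window contains an alarm with probability at least some $p_0>0$, uniformly in the starting state and in small $\epsilon$. By the Markov property, event 2 has probability at most $e^{-c/\epsilon^2}$.

*Event 3.* The terms with $\eta_j\le\epsilon^{2/5}$ contribute $O(\epsilon^{-3+16/5})=o(1)$. Put $Y_j=\min(\eta_j,1)^2\mathbf 1\{\eta_j>\epsilon^{2/5}\}$. Then event 3 implies $\sum_{j\le2T}Y_j\ge M/(4C_2)$.

The $\tau_j$ are stopping times. By (N1) with $p=a$ and the choice of $s_1$,
$$\mathbb P(\eta_j\ge a\mid\mathcal F_{\tau_j})\le Ce^{-2\vartheta a^2/\epsilon},\qquad0<a\le1.$$
Hence $\mathbb E[e^{\vartheta Y_j/\epsilon}\mid\mathcal F_{\tau_j}]\le1+Ce^{-\vartheta\epsilon^{-1/5}}$. The product of $2T+1$ such factors is at most $2$ for small $\epsilon$. By Markov's inequality, event 3 has probability at most $2e^{-c_1M/\epsilon}$.

*Event 4.* Fix the index interval $J$ and condition on the path of $X$. If $J$ has no alarm, each $k$-test imposes a condition on the increments of $w^y$ in its own interval.

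If $k\le n$, Lemma 6(a) requires an oscillation greater than $0.01$ within time $3Q^k$. Here $1/(\epsilon Q^k)\ge Q^{1/2}$. By (N1) and (3), the probability is at most
$$2R\,e^{-2c_1/(\epsilon Q^k)}\le e^{-c_1/(\epsilon Q^k)}.$$

If $k>n$, the interval has length at least $Q^{1/2}/\epsilon$, and the steps between its two ticks are regular and are not ticks. Apply $(\ast)$ and Lemma 6(b) to a subinterval. The required condition has probability at most $\frac12\le e^{-c_1/(\epsilon Q^k)}$.

These conditions are independent. So the conditional probability of no alarm in $J$ is at most $e^{-c_1\Gamma(J)/\epsilon}$. Summing over $J$, event 4 has probability at most $(2T+1)^2e^{-c_1M/(2\epsilon)}$.

Since $c_1M/2=3\gamma$, Theorem A follows. ∎

## 6. Proof of Theorem B

We use these standard facts; see [15, §§1–2] and [21]. The functions $h_t$, $t\ge1$, are uniformly Lipschitz, and $\mathcal A$ is compact. Through each point of $\mathcal A$ passes a complete curve in $\mathcal A$ that is calibrated by every critical subsolution and projects to one point of the quotient.

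For the Lagrangian $\frac12\|v-Y(x)\|^2$, constants are critical solutions. So the critical value is $0$, and these curves are orbits of $Y$. Every periodic orbit of $Y$ lies in $\mathcal A$.

Let $b$ be the drift of (7), with $M\ge C_2$. To raise the dimension, add coordinates that decay linearly to $0$. Take a Euclidean ball $\mathbb B$, centred at $0$, so large that $\frac12\mathbb B$ contains $\mathcal G\times\{0\}\times[0,4M]$ and $b(Z)\cdot Z\le-\frac12|Z|_2^2$ outside $\frac12\mathbb B$. Embed $\mathbb B$ in the manifold. Extend the Euclidean metric smoothly, and extend $b$ to a smooth field $Y$ with flow $\varphi_t$.

**Step 1: climbing has a positive price.** We claim there is $c>0$ such that every path starting in $\frac12\mathbb B\cap\{u\le1\}$ and reaching $\mathbb B\cap\{u>2M\}$ has action at least $c$.

While in $\mathbb B$, a path solves (7) with $\dot w=\dot Z-b(Z)$, and has action $S=\frac12\int|\dot w|_2^2$. Outside $\frac12\mathbb B$ we have $\frac{d}{dt}|Z|_2^2\le|\dot w|_2^2$. So a path of small action cannot leave $\mathbb B$.

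By Cauchy–Schwarz, $\operatorname{osc}(w;I)^2\le|I|\int_I|\dot w|_2^2$. For small $S$, therefore, $w^u$ is calm and $\sum_j\eta_j^2\le3S$. By Lemma 6(a), the interval $I$ of a $k$-test with no alarm satisfies $\int_I|\dot w|_2^2\ge10^{-4}Q^{-k}/3$. So $\Gamma(J)\le CS$ in Proposition 7, which gives $M\le CS$. The claim follows.

**Step 2: fine chains in the quotient.** Fix $n$ and an integer $v$ with $0\le v\le3MB^n$. Start from $z=1$, $r\in[0,1]^\Omega$, $y=0$ and $u=\lfloor v/B^n\rfloor$. Let $x$ be an idle $n$-tower with fast digits $0$, whose slow digits are the base-$B$ expansion of $v\bmod B^n$.

There are no ticks and no outputs. So $y=0$, $\alpha=0$, and $u$ is constant. The pegs become $P_n$-periodic. The control register and $r$ then evolve by periodically forced contractions. Hence, along multiples of $P_n$, the orbit converges to a periodic point $p_v\in\mathcal A$ that depends only on $n$ and $v$.

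Suppose $v\pm1$ is also in the allowed range. In $p_v$, change the slow digit of disc $n-1$ by $\pm1$. The digits $-1$ and $B$ were admitted for this purpose. The new point $p'$ is within $C8^{-n}$ of $p_v$.

Along the orbit of $p'$, at most one carry travels up the tower. If it leaves disc $0$, it shifts $u$ by exactly $\pm1$. By Lemma 4(c), $\varphi_{mP_n}(p')\to p_{v\pm1}$. So $h(p',p_{v\pm1})=0$. Since $h$ is Lipschitz,
$$d_{\mathcal A}(p_v,p_{v+1})\le C8^{-n}.\tag{10}$$

Along a subsequence of $n$, the points $p_0$ and $p_{3MB^n}$ converge to some $p,q\in\mathcal A$. They have $u(p)=0$ and $u(q)=3M$. By Step 1, $d_{\mathcal A}(p,q)\ge c$. By (10), their classes are joined by chains with arbitrarily small steps. In a compact metric space, two such points lie in the same connected component. This proves part 1.

**Step 3: chain recurrence.** In $p_{3MB^n}$, switch the base from idle to active. This is a jump of size $O(8^{-n})$. Follow the flow for time $3T_n$, which is a multiple of $P_n$.

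By Lemma 4(b), there are three ticks and no output. Since $y=0$, the first tick raises an alarm. Let $q_n$ be the point at the start of that step. Then $u(q_n)=3M$, and (U2) gives $u(\varphi_1q_n)\in[0,\frac14]$. Afterwards $u$ decreases towards $0$.

At time $3T_n$ the machine is a tower with fast digits $0$ and value $3A^n<B^n$. Switch the base back to idle. The orbit converges to that of $p_{3A^n}$. The jumps of Step 2 then lead back to $p_{3MB^n}$.

Thus $q_n$ lies on a closed chain with jumps $O(8^{-n})$, whose orbit segments have lengths tending to infinity. Any limit point $q_\infty$ of $(q_n)$ is therefore chain recurrent. By Step 1, $h(\varphi_1q_\infty,q_\infty)\ge c$. If $q_\infty$ were in $\mathcal A$, its orbit would project to one point of the quotient and this barrier would vanish. So $q_\infty\notin\mathcal A$. ∎

## 7. Proof of Theorem C

**Setting.** The Hamiltonian $H$ is smooth, strictly convex and superlinear in $p$. Its Lagrangian $\sum_i\Lambda^*(v_i-b_i(x))$ is nonnegative and vanishes only at $v=b(x)$. Since $b$ has a zero, the critical value is $0$.

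For large $R_0$, the function $\frac12(|x|_2-R_0)_+$ is a subsolution of $H=0$, and it is strict outside the ball of radius $R_0$. Hence $\mathcal A$ is compact, and paths of bounded action that start in a bounded set stay bounded. We can therefore make $b$ bounded by a modification far away, without changing $(\mathcal A,d_{\mathcal A})$. This places us in the setting of [15]. The facts recalled in §6 hold, with local Lipschitz bounds, and [15, Thm 1.1] verifies the hypothesis of Theorem C when $d\le3$.

The Lipschitz bounds also give:

$(\dagger)$ *If a bounded one-sided sequence satisfies $\sum_ih_1(x_i,x_{i+1})<\infty$, all its limit points lie in $\mathcal A$.*

**Subsequential rate functions.** By (N3), $(\mu_\epsilon)$ is exponentially tight. So every sequence $\epsilon\to0$ has a subsequence along which an LDP holds with a good rate function $S$ [22, Lemma 4.1.23]. It suffices to show that $S$ is unique.

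The noise satisfies the sample-path LDP in the uniform topology, with good rate function $\int\sum_i\Lambda^*(\dot w_i)$ [23]. The solution of (1) depends continuously on its initial state and on the noise, and these are independent. Along the subsequence, the stationary vector $(Z_{t_0},\dots,Z_{t_m})$ therefore satisfies an LDP with good rate function
$$S(x_0)+\sum_ih_{t_{i+1}-t_i}(x_i,x_{i+1}).\tag{11}$$

Stationarity gives $S(y)=\min_x[S(x)+h_t(x,y)]$. So $S$ is finite and continuous, and $S(y)-S(x)\le h(x,y)$. A backward sequence of minimizers for $t=1$ stays in the compact set $\{S\le S(y)\}$. By $(\dagger)$,
$$S(y)=\min_{a\in\mathcal A}[S(a)+h(a,y)].\tag{12}$$

**Flux balance.** Let $\mathcal A=\mathcal A^+\sqcup\mathcal A^-$, with both parts nonempty and compact. Each part is invariant under the flow of $b$. Put
$$\Phi^\pm(S)=\min\{S(a)+h(a,a'):a\in\mathcal A^\pm,\ a'\in\mathcal A^\mp\}.$$
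We claim that $\Phi^+(S)=\Phi^-(S)$.

Let $N^\pm$ be small disjoint open neighbourhoods of $\mathcal A^\pm$. Let $\pi^\pm_\epsilon$ be the probability that $Z_0\in N^\pm$ and the next integer-time visit to $N^+\cup N^-$ is in $N^\mp$. The two kinds of transition alternate, so stationarity gives $\pi^+_\epsilon=\pi^-_\epsilon$.

For every integer $m\ge1$,
$$\frac1m\mathbb P(Z_0\in N^\pm,Z_m\in N^\mp)\le\pi^\pm_\epsilon\le\sum_{k=1}^m\mathbb P(Z_0\in N^\pm,Z_k\in N^\mp)+\mathbb P(Z_1,\dots,Z_m\notin N^+\cup N^-).$$

A path from $\mathcal A^\pm$ to $\mathcal A^\mp$ can be extended along the flow, at no cost, to have integer duration. So (11) and the left inequality give $\liminf\epsilon\log\pi^\pm_\epsilon\ge-\Phi^\pm(S)$.

On the right, the exponential decay rate of the last term tends to infinity with $m$. Otherwise, (11) and a diagonal argument would produce an infinite sequence of finite total cost that lies in a compact sublevel set of $S$ and avoids $N^+\cup N^-$. This contradicts $(\dagger)$.

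For the other terms, use $h_k(a,\cdot)\ge h(a,\cdot)$ for $a\in\mathcal A$. We obtain $\limsup\epsilon\log\pi^\pm_\epsilon\le-\Phi^\pm(S)+o(1)$, where $o(1)$ vanishes as the neighbourhoods shrink. Since $\pi^+_\epsilon=\pi^-_\epsilon$, the claim follows.

**Uniqueness.** Let $S_1,S_2$ be subsequential rate functions, and put $\Delta=S_1-S_2$. On $\mathcal A$ we have $|\Delta(x)-\Delta(y)|\le d_{\mathcal A}(x,y)$. By hypothesis, $\Delta(\mathcal A)$ is then a compact set of Lebesgue measure zero.

Suppose it has more than one point. Then it has a gap $(\beta^-,\beta^+)$ with $\beta^-<\beta^+$. Take $\mathcal A^+=\mathcal A\cap\{\Delta\ge\beta^+\}$ and $\mathcal A^-=\mathcal A\cap\{\Delta\le\beta^-\}$. Flux balance gives
$$\Phi^+(S_2)+\beta^+\le\Phi^+(S_1)=\Phi^-(S_1)\le\Phi^-(S_2)+\beta^-=\Phi^+(S_2)+\beta^-,$$
which is impossible.

So $\Delta$ is constant on $\mathcal A$, and by (12) it is constant everywhere. Both rate functions have minimum $0$, so $S_1=S_2$. ∎

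## References

1. J. Xiong, J. Zhai, Large deviations for locally monotone stochastic partial differential equations driven by Lévy noise, *Bernoulli* 24 (2018); arXiv:1605.06618.
2. W. Wu, J. Zhai, J. Zhu, Large deviations for locally monotone SPDEs driven by Lévy noise, arXiv:2401.11385.
3. M. Freidlin, A. Wentzell, *Random Perturbations of Dynamical Systems*, 3rd ed., Springer, 2012.
4. Y. Gao, Y. Han, Selection principle for weak KAM solutions on $\mathbb R^n$ via large deviation principle for diffusions, arXiv:2611.03292.
5. A. Puhalskii, Large deviation limits of invariant measures, arXiv:2006.16456.
6. R. Sowers, Large deviations for the invariant measure of a reaction-diffusion equation with non-Gaussian perturbations, *Probab. Theory Related Fields* 92 (1992).
7. Z. Brzeźniak, S. Cerrai, Large deviations principle for the invariant measures of the 2D stochastic Navier–Stokes equations on a torus, arXiv:1509.00077.
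8. D. Martirosyan, Large deviations for stationary measures of stochastic nonlinear wave equations with smooth white noise, *Comm. Pure Appl. Math.* 70 (2017).
9. D. Martirosyan, Large deviations for invariant measures of white-forced 2D Navier–Stokes equation, arXiv:1602.06605.
10. Z. Liu, H. V. Tran, Y. Yu, Nonexistence of vanishing-viscosity limits for mechanical Hamiltonian ergodic problems, arXiv:2605.10478.
11. J. Mather, Examples of Aubry sets, *Ergodic Theory Dynam. Systems* 24 (2004).
12. D. Burago, S. Ivanov, B. Kleiner, On the structure of the stable norm of periodic metrics, *Math. Res. Lett.* 4 (1997).
13. J. Mather, Total disconnectedness of the quotient Aubry set in low dimensions, *Comm. Pure Appl. Math.* 56 (2003).
14. A. Sorrentino, On the total disconnectedness of the quotient Aubry set, *Ergodic Theory Dynam. Systems* 28 (2008).
15. A. Fathi, A. Figalli, L. Rifford, On the Hausdorff dimension of the Mather quotient, *Comm. Pure Appl. Math.* 62 (2009); arXiv:0711.1359.
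16. H. Whitney, A function not constant on a connected set of critical points, *Duke Math. J.* 1 (1935).
17. C. Moore, Generalized shifts: unpredictability and undecidability in dynamical systems, *Nonlinearity* 4 (1991).
18. M. Branicky, Universal computation and other capabilities of hybrid and continuous dynamical systems, *Theoret. Comput. Sci.* 138 (1995).
19. F. Hennie, R. Stearns, Two-tape simulation of multitape Turing machines, *J. ACM* 13 (1966).
20. P. Ni, J. Yan, M. Zavidovique, Selection of critical solutions in non-monotone vanishing discount problems, arXiv:2609.24032.
21. A. Fathi, *Weak KAM Theorem in Lagrangian Dynamics*, lecture notes, 2008.
22. A. Dembo, O. Zeitouni, *Large Deviations Techniques and Applications*, 2nd ed., Springer, 1998.
23. A. de Acosta, Large deviations for vector-valued Lévy processes, *Stochastic Process. Appl.* 51 (1994).
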